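\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\vol}{\operatorname{vol}}

\title{Redundancy Estimates for Sorting by Pairwise Comparisons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The redundancy of sorting is the amount by which $S(n)$, the least worst-case
number of comparisons, exceeds $\log_2 n!$. We prove that it is $O(n^{1-c})$
for an absolute constant $c>0$. The best earlier estimate known to us improves
on $O(n)$ only by a power of $\log n$.

The same estimate holds for inserting $n$ elements into a sorted list,
uniformly in the length of the list.
\end{abstract}

\section{Introduction}

Let $n$ distinct elements of a linearly ordered set be given. Their order is to
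be found by comparing two elements at a time, and each comparison may depend on
the earlier answers. Denote by $S(n)$ the least number of comparisons that
suffices for every input. There are $n!$ orders, so $S(n)\geqslant\log n!$
(here and below $\log$ has base 2). The difference $R(n)=S(n)-\log n!$ is
called the redundancy. More generally, let $S(N,n)$ be the number of
comparisons needed to add $n$ new elements to a sorted list of $N$ elements,
and put
\[
R(N,n)=S(N,n)-\log\frac{(N+n)!}{N!}\geqslant0 .
\]

The problem of estimating $S(n)$ goes back to H.~Steinhaus; see
\cite[\S5.3.1]{Knuth}. Binary insertion gives $R(n)\leqslant n$. The method of
L.~R.~Ford and S.~M.~Johnson \cite{FJ} lowers the constant factor. So do its
refinements for the worst case \cite{Manacher} and for the average case
\cite{IT,SW}. I.~S.~Sergeev \cite{Sergeev}, by inserting elements in groups,
was the first to prove that $R(n)=o(n)$. His estimate is
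$O(n\log^{-1/5}n)$, and we know of no better one. It leaves open whether the
redundancy grows as $n^{1-o(1)}$ or is smaller than $n$ by a power of $n$. We
prove that the latter is true:
\[
S(n)=\log n!+O(n^{1-c}),\qquad c>0 .
\]

We start from an idea of G.~L.~Khodak \cite{Khodak} in source coding. A block
code loses a fraction of a bit whenever the information in a word is rounded to
an integer. Khodak prolongs each word until its information is almost an
integer, and shows that the words for which this takes too long have small
total probability. Binary insertion has the same defect: an element with $\ell$
possible places costs $\lceil\log\ell\rceil$ comparisons. We therefore continue
to work on an element until $\log\ell$ is just below an integer.

The difficulty is that this work must itself lose almost nothing. Every
comparison must nearly halve the set of possibilities, and halving an interval
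does not change the fractional part of $\log\ell$. We change it by comparing
new elements with each other. Two suitably chosen intervals with a common
midpoint yield an interval of prescribed length (Lemma~8). Taking apart large
tournaments supplies the intervals from which to choose (Lemma~7).

Several devices are borrowed. Insertion into ranges of nearly $2^k$ places is
central to \cite{FJ,Sergeev}. Keeping a stock of partial orders and reusing
their fragments comes from \cite{SPP}. The quadratic potential of Section~2 is
in the spirit of \cite{Blackwell}, and duality between amortized cost and
additive functionals is familiar from \cite{Strassen,RZ}.

\section{Relation between the cost of a search and prices of cells}

Fix an integer $G\geqslant2$ and a real $\theta\geqslant1$, and put
$\varepsilon=1/G$. In the \emph{auxiliary problem} there are $m$ unknown
distinct non-integer points of $[0,G]$. At cost 1 we may compare two points, or
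a point and an integer. A point known to lie between integers $l<u$ may be
\emph{removed} at cost
\[
\lceil\log(\theta(u-l))\rceil-\log\theta .
\]
All points are to be removed. In Section~6 the integers will become elements of
a sorted list, and removal will become binary insertion.

A \emph{configuration} is a finite partially ordered set of unknowns $x$, each
having a range $[l_x,u_x]$ with $l_x<u_x$, such that $l_x\leqslant l_y$ and
$u_x\leqslant u_y$ whenever $x\prec y$. The vectors that respect the ranges and
the order form a convex polytope, whose projections are the ranges. Its volume
is denoted by $\vol$. List the $k$ unknowns in an order extending $\prec$, and
map each range affinely onto $[0,1]$. The polytope then contains the simplex
\begin{equation}
0\leqslant t_1\leqslant\dots\leqslant t_k\leqslant1 . \label{simplex}
\end{equation}
In particular, the product of the lengths of the ranges is at most $k!$ times
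the volume.

A \emph{tournament} of order 0 is a single unknown, its root. A tournament of
order $i+1$ consists of two tournaments of order $i$ with a relation between
their roots; the larger of these is the new root.

Let $g=2^r\geqslant32$ be a constant, to be fixed in Section~5. A \emph{cell}
of order $i$ with $k$ roots is a configuration of the following form.
\begin{itemize}
\item Its order is generated by $k$ disjoint tournaments of order $i$ and some
relations between their roots.
\item Every non-root has range $[z,u]$, where $u$ is the upper end of the range
of its root. The number $z$, the \emph{base}, is common to the whole cell.
\item We have $k\leqslant g$ and $2^i\leqslant G$, and all ranges lie in
$[0,G]$.
\end{itemize}
Mirror images under $x\mapsto G-x$ are also cells. Cells are considered up to
renaming of the unknowns. A cell with one unknown is just an interval $I$, of
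length $|I|$. By $T_i(I)$ we denote the tournament of order $i$ all of whose
ranges equal $I$. If $2^s\leqslant g$, a cell of order $i+s$ with one root is
also a cell of order $i$ with $2^s$ roots.

We use three operations.
\begin{itemize}
\item A \emph{cut} of $P$ along a root $x$ at a level $c\in(l_x,u_x)$ gives two
cells $P_{\leqslant c}$ and $P_{\geqslant c}$. They are obtained by imposing
$x\leqslant c$ or $x\geqslant c$ and shortening the ranges accordingly.
\item Cells $Q_1,\dots,Q_k$, $k\leqslant g$, form a \emph{weakening} of $P$ if
they arise by dividing the unknowns into groups, deleting some relations
(including all those between groups), and enlarging some ranges.
\item The \emph{rounding} $\bar P$ is obtained by replacing every range $[l,u]$
with $[\lceil l\rceil-1,\lfloor u\rfloor+1]$.
\end{itemize}

Let $v(P)$ be a real function that depends only on $\bar P$, and call
\[
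\pi(P)=v(P)-\log\vol P
\]
the \emph{excess} of $P$. We call $v$ a \emph{price} if the following
conditions and their mirror images hold.
\begin{enumerate}
\item[(P1)] $v(P)\leqslant\sum_s v(Q_s)+\varepsilon$ for every weakening.
\item[(P2)] $v(P)\leqslant1+\max\{v(P_{\leqslant c}),v(P_{\geqslant c})\}
+\varepsilon$ for every cut.
\item[(P3)] $2\pi(T_i(I))\leqslant\pi(T_{i+1}(I))+\varepsilon$.
\item[(P4)] Let $I\subset J$ have a common midpoint, and let $\pi(I)$ and
$\pi(J)$ exceed $\log(1+2/|I|)+\varepsilon$. Let $x\in I$ and $z\in J$. Then
one of the two cells given by $z\leqslant x$ and by $x\leqslant z$ has excess
at least $\pi(I)+\pi(J)-\varepsilon$.
\item[(P5)] $v(I)\leqslant\lceil\log(\theta(|I|+2))\rceil-\log\theta
+\varepsilon$.
\end{enumerate}

\begin{theorem}
There is a positive integer $A$, depending only on $g$, with the following
property. If $v([0,G])\leqslant\beta$ for every price $v$, then for every $m$
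the auxiliary problem can be solved at worst-case cost at most
$m(\beta+\varepsilon)+G^A$.
\end{theorem}

\begin{proof}
A rounded cell is determined by its order, a bounded amount of combinatorial
data, and at most $2g+1$ integers in $[-1,G+1]$. So there are $G^{O(1)}$
rounded cells. A \emph{stock} is a vector $\mathbf n=(n_Q)$ of non-negative
integers indexed by them. Let $C(m',\mathbf n)$ be the least worst-case cost of
removing $m'$ fresh points of $[0,G]$ together with, for each $Q$, $n_Q$
disjoint groups of points known to satisfy $Q$. Put
$\lambda=\varepsilon/(g+2)^2$ and
\[
F(m',\mathbf n)=C(m',\mathbf n)-m'(\beta+\varepsilon)
-\sum_Q\Bigl(n_Q\log\vol Q+\frac\lambda2n_Q^2\Bigr).
\]
A cell has at most $gG$ unknowns. By (\ref{simplex}), removing all points of
$Q$ at once costs at most $\log\vol Q+H$, where $H=gG+\log((gG)!)$. Hence $F$
attains a maximum over $0\leqslant m'\leqslant m$ and all stocks. Let
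$(m',\mathbf n)$ be a point of maximum, and define
\[
v(P)=\log\vol\bar P+\lambda n_{\bar P}.
\]

Suppose that an action of cost $\kappa$ takes one or two cells present in the
stock and, in each outcome, returns at most $g$ cells. If $\Delta$ is the
change of the stock, then
$C(m',\mathbf n)\leqslant\kappa+\max_\Delta C(m',\mathbf n+\Delta)$. By
maximality of $F$,
\[
C(m',\mathbf n+\Delta)-C(m',\mathbf n)\leqslant
\sum_Q\Delta_Q(\log\vol Q+\lambda n_Q)+\frac\lambda2\sum_Q\Delta_Q^2 ,
\]
and the last term is at most $\varepsilon$. So in some outcome the sum of $v$
over the cells taken is at most $\kappa+\varepsilon$ plus its sum over the
cells returned.

Apply this to five actions: forgetting information, comparing a root with
$\lceil c\rceil$, comparing the roots of two equal tournaments, comparing two
points, and removing a point. This gives (P1)--(P5) whenever the required cells
are in stock. For (P3) and (P4) we use the fact that each outcome has half the
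product of the two original volumes.

If $n_{\bar P}=0$, then (P1), (P2) and (P5) follow from the same inequalities
for the logarithms of the volumes of the rounded cells, since always
$v(Q)\geqslant\log\vol\bar Q$. In the same way (P3) holds, with error
$2\lambda$, if there are fewer than two copies of the tournament. The
hypothesis of (P4) forces $n_{\bar I},n_{\bar J}\geqslant2$. Thus $v$ is a
price.

If $m'\geqslant1$, move a fresh point into the stock as the rounding of
$[0,G]$. This does not decrease $C$, so maximality of $F$ gives
$v([0,G])\geqslant\beta+\varepsilon-\lambda/2>\beta$, a contradiction.
Therefore $m'=0$, and
\[
C(m,\mathbf 0)-m(\beta+\varepsilon)\leqslant F(0,\mathbf n)\leqslant
\sum_Q\Bigl(Hn_Q-\frac\lambda2n_Q^2\Bigr)\leqslant\sum_Q\frac{H^2}{2\lambda}
\leqslant G^A .\qedhere
\]
\end{proof}

In Sections 3--5 we fix a price and show that $\pi(I)=O(|I|^{-\gamma})$ for
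some $\gamma>0$. No constant will depend on $G$, $\theta$ or the price.

\section{On cutting cells into nearly equal parts}

Given an interval $I$, take the increasing linear coordinate in which
$I=[0,1]$. A cell \emph{over $I$} is a non-mirrored cell with base 0 and ranges
in $[0,1]$. The excess is always computed in the original units.

The volume of $T_i([0,x])$ is proportional to $x^{2^i}$. We therefore describe
each root $x$ of a cell of order $i$ by the coordinate $X=x^{2^i}$. In these
coordinates the $k$ roots of a cell $P$ form a configuration in $[0,1]^k$.
Denote its volume by $\nu(P)$. Then $\vol P$ equals $\nu(P)$ times the $k$th
power of a factor that depends only on $i$ and $I$. We call $P$ a \emph{box} if
the polytope of its roots is the product of their ranges.

To cut $P$ \emph{along a sequence} of $h$ roots means to cut it along the first
root, then to cut both parts along the second, and so on. The levels may differ
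from part to part. This gives $2^h$ parts.

\begin{lemma}
Let a cell with $k$ roots be cut so that each side has at least a quarter of
the volume. Then on each side the range of the cut coordinate $X$ has at most
$(3/4)^{1/k}$ of its former length. If such cuts are made along all roots in
cyclic order, then after a number of cuts depending only on $k$ one of the
parts is a box.
\end{lemma}

\begin{proof}
By convexity, a side that keeps a fraction $t$ of the range contains a
homothetic copy of the polytope with ratio $t$. So $t^k\leqslant3/4$. Continue
until all ranges are shorter than $1/(2k+2)$ of the original ones. Consider the
part that contains the point $t_s=s/(k+1)$ of the simplex (\ref{simplex}). The
product of its ranges lies in this simplex, so the part is a box.
\end{proof}

The next lemma says that a cell of nearly largest excess passes its excess on
to all of its parts.

\begin{lemma}
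For every $h$ there is $\zeta_h>0$ with the following property. Let
$\varepsilon\leqslant\zeta\leqslant\zeta_h$. Suppose that
$\pi(Q)\leqslant\pi(P)+\zeta$ for all cells $Q$ obtained from $P$ by cuts and
having $\vol Q\geqslant4^{-h}\vol P$. Then $P$ can be cut along any given
sequence of $h$ roots so that:
\begin{enumerate}
\item[a)] every cut leaves a fraction $1/2+O(\zeta)$, and at least $1/4$, of
the volume on each side;
\item[b)] every part has excess at least $\pi(P)-O(\zeta)$;
\item[c)] the arithmetic mean of the excesses of the $2^h$ parts is at least
$\pi(P)-h\varepsilon$.
\end{enumerate}
The implied constants depend only on $h$.
\end{lemma}

\begin{proof}
Let $h=1$. Call a side \emph{heavy} if its price is at least
$v(P)-1-\varepsilon$. By (P2), every cut has a heavy side. Choose $c_1<c_2$ so
that $P_{\leqslant c_1}$ and $P_{\geqslant c_2}$ each have a quarter of the
volume. Their prices are at most $v(P)-2+\zeta$, so they are not heavy. Hence
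$P_{\leqslant c_2}$ is heavy.

The price of $P_{\leqslant c}$ depends only on $\lfloor c\rfloor$, and that of
$P_{\geqslant c}$ only on $\lceil c\rceil$. So there is a least
$c\in(c_1,c_2]$ with $P_{\leqslant c}$ heavy, and it is an integer. For $c'$
slightly below $c$ the side $P_{\geqslant c'}$ must be heavy, and it has the
same price as $P_{\geqslant c}$. Thus both sides $Q_1,Q_2$ of the cut at $c$
are heavy. If $q_1,q_2\in[1/4,3/4]$ are their fractions of the volume, then
\[
\pi(P)+\zeta\geqslant\pi(Q_s)\geqslant\pi(P)-\log(2q_s)-\varepsilon .
\]
Since $q_1+q_2=1$, this gives a) and b). It gives c) because
$4q_1q_2\leqslant1$.

By b), each side satisfies the hypothesis for $h-1$, with $O(\zeta)$ in place
of $\zeta$. The general case follows by induction.
\end{proof}

Now let $T\subset[0,1]^g$ be the polytope of a tournament of order $r$ with all
ranges $[0,1]$. Its coordinates form $g/2$ tournaments of order 1, which we
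write as $X_p\leqslant Y_p$. Suppose that $T$ has been cut into parts $Q$. Call
a pair $(Q,p)$ \emph{free} if the range of $X_p$ in $Q$ has the form
$[0,e^{-\xi}]$ with $\xi\leqslant6$, and lies strictly to the left of the range
of $Y_p$. In this case $X_p$ splits off from $Q$ as a direct factor.

\begin{lemma}
There is a sequence of coordinates, depending only on $g$, with the following
property. Cut $T$ along it into exact halves, and choose $(Q,p)$ uniformly at
random. Then for every $t\in[1,6]$
\begin{equation}
\Pr\{(Q,p)\text{ is free and }1/g\leqslant t-\xi\leqslant6/g\}
\geqslant e^{-12}/g . \label{free}
\end{equation}
If the cuts instead leave fractions $1/2+O(\zeta)$, with $\zeta$ small, then
the ends of all ranges move by $O(\zeta)$, with a constant depending on $g$.
\end{lemma}

\begin{proof}
First cut cyclically along the $Y_p$ until all their ranges are shorter than a
small number $\omega$, as Lemma~1 allows. Call the resulting parts
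intermediate. Then cut once along each $X_p$.

Let $Y_p\in[y,y+\omega]$ in an intermediate part. Before the cut along $X_p$,
this coordinate is uniform on $[0,Y_p]$ given all the others. So the level of
that cut lies in $[y/2,(y+\omega)/2]$. Suppose that the intermediate part
contains a point with
\begin{equation}
t-5/g\leqslant\ln(2/Y_p)\leqslant t-2/g . \label{window}
\end{equation}
Exactly half of its final parts lie on the lower side of the cut along $X_p$.
If $\omega$ is small in terms of $g$, all of these satisfy the event in
(\ref{free}).

A uniform point of $T$ is obtained by playing a tournament on $g$ independent
uniform numbers and renaming them. The renaming only permutes the pairs of the
first round. So for random $p$ the variable $Y_p$ is distributed as the maximum
of two uniform numbers, and $\ln(2/Y_p)$ has density $8e^{-2x}$ for $x>\ln2$.
Thus (\ref{window}) has probability at least $24e^{-12}/g$, and (\ref{free})
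follows.

The last claim is proved by induction over the cuts. If the earlier levels have
moved by $O(\zeta)$, then the volume of a part below any given level changes by
$O(\zeta)$. In the unperturbed part, which is convex, the derivative of this
volume is bounded away from zero near the median. So the next level also moves
by $O(\zeta)$. Finally, each end of a range is a maximum or a minimum of some
of the levels and the numbers $0,1$.
\end{proof}

\section{Estimates of the excess of tournaments}

Fix an interval $I$ and a real number $b$. For a cell $P$ over $I$ put
\[
\sigma(P)=\pi(P)-b\cdot(\text{number of unknowns of }P).
\]
The first lemma extends a bound from one root to several.

\begin{lemma}
Let $0<\eta<1$, and let $\alpha>0$ be sufficiently small in terms of $g$ and
$\eta$. Let $a\geqslant\varepsilon/\alpha$. Suppose that
$\sigma(P)\leqslant a\,\nu(P)^{-\alpha}$ for all cells over $I$ of order $i$
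with one root. Then $\sigma(P)\leqslant(k+\eta)a\,\nu(P)^{-\alpha}$ for those
with $k$ roots.
\end{lemma}

\begin{proof}
Delete the relations between the roots. Each of the $k$ resulting cells has
$\nu\geqslant\nu(P)$. Put $x=a\,\nu(P)^{-\alpha}$, so that
$\varepsilon\leqslant\alpha x$. By (P1) and (\ref{simplex}),
\begin{equation}
\sigma(P)\leqslant(k+\alpha)x+\log k!\,, \label{crude}
\end{equation}
and for a box the last term can be omitted.

In particular, the supremum $U$ of $\sigma(P)\nu(P)^\alpha$ over cells with $k$
roots is finite. Suppose that $U>(k+\eta)a$. Choose $P$ for which this quantity
exceeds both $(k+\eta)a$ and $(1-\alpha)U$. By (\ref{crude}), $x$ and
$\sigma(P)$ are bounded in terms of $g$ and $\eta$.

Let $h$ be the number of cuts in Lemma~1. Every cell $Q$ in the hypothesis of
Lemma~2 satisfies $\sigma(Q)\leqslant4^{h\alpha}\sigma(P)/(1-\alpha)$. So that
lemma applies with $\zeta=O(\alpha)\sigma(P)$. One of the parts is a box $Q$,
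and
\[
(1-O(\alpha))(k+\eta)x\leqslant\sigma(Q)\leqslant(k+\alpha)4^{h\alpha}x .
\]
This is impossible for small $\alpha$.
\end{proof}

Repeated use of Lemma~4 gives a bound that more than doubles with each order.
We need slower growth. It is available when the tournaments $T_j([0,s])$ are
already under control.

\begin{lemma}
There is an absolute constant $\Gamma\in(1,2)$, independent of $g$, such that
the following holds for all $\alpha$ sufficiently small in terms of $g$. Let
$\mu\geqslant\varepsilon/\alpha$. Suppose that
$\sigma(P)\leqslant\mu\,\nu(P)^{-\alpha}$ whenever $P$ is a subinterval of $I$,
or $P=T_j([0,s])$ with $j<i$ and $s\leqslant1$. Then every cell over $I$ of
order $j\leqslant i$ with one root satisfies
\[
\sigma(P)\leqslant2\mu\Gamma^j\nu(P)^{-\alpha}.
\]
For cells with several roots the same holds with an extra factor $g+1$.
\end{lemma}

\begin{proof}
The last claim follows from the first by Lemma~4. We prove the first by
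induction on $j$; the case $j=0$ is given. Let $\eta\leqslant1/8$ be a small
absolute constant, let $\Gamma=2-\eta/2$, and let $a=2\mu\Gamma^{j-1}$.

Regard a cell $P$ of order $j$ with one root as a cell $P'$ of order $j-1$ with
two roots. Their polytope is the trapezoid
\[
0\leqslant X\leqslant Y,\qquad l\leqslant Y\leqslant u,
\]
and $\nu(P')=\nu(P)/2$. Put $x=a\,\nu(P')^{-\alpha}$, and suppose that
$\sigma(P)>(2-\eta)x$.

Delete the relation $X\leqslant Y$. The factor containing $X$ has the form
$T_{j-1}([0,s])$, and $\mu\leqslant a/2$. Hence
$\sigma(P)\leqslant(3/2+\alpha)x+1$, and so $x\leqslant4$. By Lemma~4, the
cells in the hypothesis of Lemma~2 with $h=2$ satisfy
$\sigma\leqslant(2+\eta)16^\alpha x\leqslant(2+2\eta)x$. So Lemma~2 applies
with $\zeta=3\eta x\leqslant12\eta$.

Cut along $Y$ and take the upper side, on which
$Y\geqslant(2^{-1/2}-O(\zeta))u$. Then cut along $X$ and take the lower side,
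on which $X\leqslant(1/2+O(\zeta))u$. The resulting part $Q$ is a box, and its
first factor again has the form $T_{j-1}([0,s])$. Therefore
\[
(2-O(\eta))x\leqslant\sigma(Q)\leqslant(3/2+\alpha)16^\alpha x ,
\]
with an absolute implied constant. For small $\eta$ this is a contradiction.
Thus
$\sigma(P)\leqslant(2-\eta)2^\alpha a\,\nu(P)^{-\alpha}
\leqslant\Gamma a\,\nu(P)^{-\alpha}$.
\end{proof}

Fix such an $\alpha\leqslant1/8$. From now on, implied constants may depend on
$g$ and $\alpha$. For $0<\gamma\leqslant\alpha$ put
\[
K=\sup_I\pi(I)\,|I|^\gamma .
\]
This is finite, because (P5) gives
\begin{equation}
\pi(I)\leqslant2+\log(1+2/|I|). \label{trivial}
\end{equation}
We shall use the elementary inequality
\begin{equation}
x^\tau-1\leqslant\tau(x-1)\qquad(x>0,\ 0\leqslant\tau\leqslant1). \label{conc}
\end{equation}

\begin{lemma}
If $K\geqslant1/\gamma$, then for all $i$ and $I$
\[
2^{-i}\pi(T_i(I))\leqslant(1+O(\gamma))K|I|^{-\gamma}.
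\]
\end{lemma}

\begin{proof}
Let $K_0=K$ and $K_i=K_{i-1}\bigl(1+2(\gamma/\alpha)(\Gamma/2)^i\bigr)$. Then
$K_i\leqslant(1+O(\gamma))K$. We show by induction that
$2^{-i}\pi(T_i(I))\leqslant K_i|I|^{-\gamma}$.

Take $b=K_{i-1}|I|^{-\gamma}$ and $\mu=\gamma b/\alpha$. Since
$b\geqslant K/G$, we have $\mu\geqslant\varepsilon/\alpha$. For $P=T_j([0,s])$
with $j<i$ we have $\nu(P)=s^{2^j}$. The induction hypothesis and (\ref{conc})
give
\[
\sigma(P)\leqslant2^jb\,(s^{-\gamma}-1)\leqslant\mu\,\nu(P)^{-\alpha}.
\]
The same holds for subintervals of $I$. By Lemma~5,
$\pi(T_i(I))\leqslant2^ib+2\mu\Gamma^i$, as required.
\end{proof}

\section{Intervals with nearly the largest excess}

Put $B=3e^{12}$, and fix $g=2^r$ so large that
\begin{equation}
g\geqslant2B^2\Gamma^r . \label{g}
\end{equation}
This is possible because $\Gamma<2$ does not depend on $g$.

For $\eta\leqslant1/10$, call an interval $I$ \emph{$\eta$-extremal} if
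$\pi(I)\geqslant(1-\eta)K|I|^{-\gamma}$. By (\ref{trivial}) there is a number
$K^*(\gamma)\geqslant1/\gamma$ such that, when $K\geqslant K^*(\gamma)$, all
such intervals have length at least 1. In that case the number
$M=K|I|^{-\gamma}$ attached to an extremal interval satisfies
\begin{equation}
M\leqslant4,\qquad
\varepsilon\leqslant|I|^{-1}\leqslant|I|^{-1/2}\leqslant\gamma M . \label{M}
\end{equation}

We show that one extremal interval forces many others.

\begin{lemma}
For every $\eta'\in(0,1/10]$ there is $\eta\in(0,\eta']$ with the following
property. Let $\gamma\leqslant\eta$ and $K\geqslant K^*(\gamma)$, and let $I$
be $\eta$-extremal. Then the initial segment of $I$ of length $s|I|$ is
$\eta'$-extremal for all $s\in[e^{-6},e^{-1}]$ outside a set of measure at most
$\eta'$. The same holds for final segments.
\end{lemma}

\begin{proof}
By symmetry it suffices to treat initial segments. Put
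\[
M=K|I|^{-\gamma},\qquad\mu=\sqrt\eta\,M,\qquad\rho=\eta'M/10,\qquad
a_j=\mu\Gamma^{rj}.
\]
Let $L$ be the least integer with $(g/B)^L\geqslant1/\mu$. As $\eta\to0$, we
have $L\to\infty$ uniformly. By (\ref{g}) and (\ref{M}), for small $\eta$,
\begin{equation}
g^L\leqslant(g/\mu)^2\leqslant G,\qquad B^La_L\leqslant g\,2^{-L}. \label{L}
\end{equation}
In particular, tournaments of order $rL$ are cells, and all $a_j$ with
$j\leqslant L$ are small.

a) \emph{Choice of a tournament.} Write $I=[0,1]$ and
$f(s)=g^{-L}\pi(T_{rL}([0,s]))$. Iterating (P3) gives
\begin{equation}
\pi(T_i([0,s]))\leqslant2^if(s)+\varepsilon\qquad(i\leqslant rL). \label{up}
\end{equation}
In particular $f(1)\geqslant(1-2\eta)M$. By Lemma~6 and (\ref{conc}),
$f(s)-f(1)\leqslant O(\eta M)s^{-\alpha}$.

Choose $s_0\in(0,1]$ at which $f(s)-\mu s^{-\alpha}$ is within
$\varepsilon g^{-L}$ of its supremum and is no smaller than at $s=1$. Then
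$\mu(s_0^{-\alpha}-1)\leqslant O(\eta M)s_0^{-\alpha}$, so
$s_0=1-O(\sqrt\eta)$. Put $b=f(s_0)\geqslant(1-2\eta)M$. Change the coordinate
so that $[0,s_0]$ becomes $[0,1]$, and define $\nu$ and $\sigma$ for this
interval and this $b$.

For $P=T_i([0,s])$ with $i\leqslant rL$, the choice of $s_0$, together with
(\ref{up}) and (\ref{conc}), gives
\[
\sigma(P)\leqslant2\mu\,2^i(s^{-\alpha}-1)+2\varepsilon
\leqslant2\mu\,\nu(P)^{-\alpha}.
\]
For a subinterval $J$ we have
$\sigma(J)\leqslant M(s_0\nu(J))^{-\gamma}-b\leqslant
O(\eta M)\nu(J)^{-\alpha}$. So Lemma~5 applies with $2\mu$ in place of $\mu$.
Every cell of order $i\leqslant rL$ over our interval satisfies
\begin{equation}
\sigma(P)\leqslant O(\mu\Gamma^i)\,\nu(P)^{-\alpha}. \label{all}
\end{equation}
Define the \emph{deficit}
\[
D_j(t)=\max\{0,\,-\sigma(T_{rj}([0,e^{-t}]))\}.
\]
By the choice of $b$, $D_L(0)=0$.

b) \emph{Taking a tournament apart.} Let $1\leqslant j\leqslant L$ and
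$0\leqslant t'\leqslant8g^{-j}$. Suppose that $\zeta=D_j(t')+a_j$ is smaller
than a suitable constant. Regard $P=T_{rj}([0,e^{-t'}])$ as a cell of order
$r(j-1)$ with $g$ roots. Their polytope is $T$ scaled by
$\exp(-t'g^{j-1})$, so $\nu(P)$ is bounded below by a constant. By (\ref{all}),
Lemma~2 applies, with $O(\zeta)$ in place of $\zeta$, to the sequence of
Lemma~3.

By the last claim of Lemma~3, for each free pair $(Q,p)$ the corresponding part
$Q'$ of $P$ has a direct factor $T_{r(j-1)}([0,e^{-t''}])$, where
\begin{equation}
t''=t'+\xi g^{1-j}+O(\zeta g^{-j}),\qquad0\leqslant t''\leqslant8g^{1-j}.
\label{shift}
\end{equation}
Split all such factors off $Q'$, using (P1). Each of them, and also the
remaining cell, has $\nu\geqslant\nu(Q')$, and hence $\sigma\leqslant O(a_j)$
by (\ref{all}). So the deficits of these factors add up to at most
$-\sigma(Q')+O(a_j)$. Average over the parts by Lemma~2c), and divide by the
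number $g/2$ of indices $p$. We obtain
\begin{equation}
\mathbf E\bigl[\mathbf 1_{\rm free}\,D_{j-1}(t'')\bigr]\leqslant
\frac2g\bigl(D_j(t')+O(a_j)\bigr). \label{step}
\end{equation}

c) \emph{Averaging.} To absorb the error in (\ref{shift}), let $W\geqslant1$ be
a large constant, put $w_j=W(g^{-j}+\rho)$, and define for real $t$
\[
u_j(t)=\min\Bigl\{\rho,\ \inf_{0\leqslant t'\leqslant8g^{-j}}
\bigl(w_jD_j(t')+|t-t'|\bigr)\Bigr\}.
\]
We claim that
\begin{equation}
\mathbf E\bigl[\mathbf 1_{\rm free}\,u_{j-1}(t+\xi g^{1-j})\bigr]
\leqslant3u_j(t)+O(w_ja_j). \label{u}
\end{equation}
This is clear if $u_j(t)=\rho$. Otherwise take any admissible $t'$ with
$w_jD_j(t')+|t-t'|<\rho$. Then $D_j(t')<1/W$, so b) applies. Use $t''$ in the
definition of $u_{j-1}$. Since $w_{j-1}\leqslant gw_j$, (\ref{shift}) and
(\ref{step}) bound the left side of (\ref{u}) by
\[
2w_j\bigl(D_j(t')+O(a_j)\bigr)+|t-t'|+O(\zeta g^{-j}).
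\]
For large $W$ the last term is at most $w_j\zeta$. Taking the infimum over $t'$
proves (\ref{u}).

Let $\bar u_j$ be the mean of $u_j$ on $[g^{-j},6g^{-j}]$. Integrate (\ref{u})
over this interval. By (\ref{free}), the integral of the left side is at least
$e^{-12}/g$ times the integral of $u_{j-1}$ over $[g^{1-j},6g^{1-j}]$. Hence
\[
\bar u_{j-1}\leqslant B\bar u_j+O(w_ja_j).
\]
Since $D_L(0)=0$, we have $\bar u_L\leqslant6g^{-L}$. By (\ref{g}) and
(\ref{L}),
\[
\bar u_0\leqslant6(B/g)^L+O\Bigl(\sum_{j=1}^L(g^{-j}+\rho)B^ja_j\Bigr)
=O(\mu+\rho\,2^{-L}).
\]
So the measure of the set of $t\in[1,6]$ with $u_0(t)=\rho$ tends to zero
uniformly as $\eta\to0$.

For any other $t\in[1,6]$ there is $t'$ with $|t-t'|<\rho$ and $D_0(t')<\rho$.
Enlarging $[0,e^{-t'}]$ by (P1), we get
\[
\pi([0,e^{\rho-t}])\geqslant b-\rho-2\rho\log e-\varepsilon
\geqslant b-5\rho\geqslant(1-2\eta-\eta'/2)M .
\]
This is the initial segment of $I$ of relative length $s=s_0e^{\rho-t}$. For
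small $\eta$ it is $\eta'$-extremal. As $t$ runs over $[1,6]$, the number $s$
covers $[e^{-6},e^{-1}]$ except for a length at most
$\eta'/100+O(\sqrt\eta)$. The lemma follows.
\end{proof}

By (P5), an interval $I$ has almost no excess if $\log(\theta|I|)$ is just
below an integer. Such intervals are rare and could all lie in the exceptional
sets of Lemma~7. We now produce one from two extremal intervals.

\begin{lemma}
There is an absolute constant $\gamma>0$ such that $K<K^*(\gamma)$ for every
price.
\end{lemma}

\begin{proof}
Let $\eta$ be a small constant. Let $\eta_1$ be the number given by Lemma~7 for
$\eta'=\eta$, and $\eta_2$ the number given for $\eta'=\eta_1$. Put
$\gamma=\min\{\eta_2,\alpha\}$, and suppose that $K\geqslant K^*(\gamma)$. Take
an $\eta_2$-extremal interval $I_0$, put $M=K|I_0|^{-\gamma}$, and use the
coordinate in which $I_0=[0,1]$.

Apply Lemma~7 to the initial segments of $I_0$, and then to the final segments
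of those that are $\eta_1$-extremal. By Fubini's theorem, the interval
$[s-d,s]$ is $\eta$-extremal for all
\begin{equation}
(s,d)\in[1/5,1/3]\times[1/1000,1/15] \label{rect}
\end{equation}
outside a set of area at most $2\eta$.

Let $\chi=(\sqrt2-1)/2$. Choose $\ell$ such that $\log(\theta\ell)$ is an
integer and $1/100\leqslant\ell/(\chi|I_0|)<1/50$. Put
\[
d_0=2^{-M/10}\,\frac{\ell}{\chi|I_0|}\in[0.007,\,0.02].
\]
For $y\in[1/4,3/10]$ and $\tau\in[1.1,1.2]$, let $I$ and $J$ be the intervals
with midpoint $y$ and relative lengths $d_0/\tau$ and $d_0\tau$. Each of the
two resulting maps from $(y,\tau)$ to the rectangle (\ref{rect}) is injective,
and its Jacobian is bounded away from zero. So for small $\eta$ we can choose
$(y,\tau)$ for which both $I$ and $J$ are $\eta$-extremal.

By (\ref{M}), condition (P4) applies. It gives a cell $P$ in unknowns $x\in I$
and $z\in J$ with $\pi(P)\geqslant2M-O(\eta M)$. We treat the case
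$z\leqslant x$; in the other case, exchange upper and lower sides below.

Apply Lemma~4 over $I_0$ with $i=0$, $b=M$ and $a=\gamma M/\alpha$. Its
hypothesis holds by (\ref{conc}) and (\ref{M}). It shows that every cell cut
from $P$ with at least $4^{-3}$ of its volume has excess at most
$2M+O(\eta M)$. So Lemma~2 applies to the sequence $z,x,z$, with
$\zeta=O(\eta M)$. We follow one of its parts.
\begin{itemize}
\item The cell $P$ is a trapezoid of area $d_0^2/2$. Since $\tau^2<3/2$, the
upper side of the cut along $z$ is a right isosceles triangle with legs
$2^{-1/2}d_0(1+O(\zeta))$.
\item On the upper side of the cut along $x$, the range of $x$ is a fraction
$1-2^{-1/2}+O(\zeta)$ of a leg.
\item The lower side of the last cut, along $z$, is a box $I'\times J'$, as in
the proof of Lemma~5. This cut leaves the range $I'$ of $x$ unchanged.
\end{itemize}
Since $2^{-1/2}(1-2^{-1/2})=\chi$, in the original units
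\begin{equation}
|I'|=2^{-M/10}\,\ell\,(1+O(\eta M)). \label{hit}
\end{equation}
By Lemma~2b) and (P1), $\pi(I')+\pi(J')\geqslant2M-O(\eta M)$. The ratio
$|J'|/|I_0|$ is bounded below, so $\pi(J')\leqslant M+O(\eta M)$. Hence
\[
\pi(I')\geqslant M-O(\eta M).
\]
On the other hand, (\ref{hit}) and (\ref{M}) give $|I'|+2\leqslant\ell$ for
small $\eta$. As $\log(\theta\ell)$ is an integer, (P5) yields
$v(I')\leqslant\log\ell+\varepsilon$, and so
\[
\pi(I')\leqslant M/10+O(\eta M).
\]
For small $\eta$ the last two estimates are incompatible.
\end{proof}

\section{Construction of the sorting procedure}

\begin{theorem}
There are absolute constants $c>0$ and $C$ such that
\[
R(N,n)\leqslant Cn^{1-c}\qquad(N\geqslant0,\ n\geqslant1).
\]
\end{theorem}

\begin{proof}
By Lemma~8, every price satisfies
$v([0,G])\leqslant\log G+K^*(\gamma)G^{-\gamma}$. Let $m=G^{A+1}$. By
Theorem~1, for every $\theta$ the auxiliary problem with $m$ points can be
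solved at cost
\begin{equation}
m\log G+O(mG^{-\gamma}). \label{aux}
\end{equation}
Binary insertion gives $R(N,n)\leqslant n$, so we may assume that $n$ is large.
Take $G=\lfloor n^{1/(2A+6)}\rfloor$.

Add the first $\lceil\sqrt n\,\rceil$ elements by binary insertion. Add the
others in batches of $m$, and the last fewer than $m$ again by binary
insertion. The binary insertions contribute $O(\sqrt n)$ to the redundancy.

Consider one batch, and let the list have $N'\geqslant G^{A+3}$ elements at its
start. Divide its $N'+1$ places into $G$ consecutive non-empty runs of at most
$\lceil(N'+1)/G\rceil$ places. Identify the list elements that separate the
runs with the integers $1,\dots,G-1$. The elements of the batch can then be
regarded as non-integer points of $[0,G]$, with all order relations preserved.

Run the procedure for the auxiliary problem with
$\theta=\lceil(N'+1)/G\rceil+m$. Each of its comparisons is either an actual
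comparison or has a known answer. When it removes a point lying between $l$ and
$u$, insert that element into the current list by binary search. The element
has at most $\theta(u-l)$ possible places, including those created by earlier
elements of the batch. So the insertion takes at most $\log\theta$ more
comparisons than the cost of the removal.

We have $\theta G\leqslant N'+1+(m+1)G\leqslant(N'+1)(1+2/G)$. By (\ref{aux}),
the number of comparisons spent on the batch is at most
\[
m\log(\theta G)+O(mG^{-\gamma})\leqslant
\sum_{i=1}^m\log(N'+i)+O(mG^{-\gamma}).
\]
Summing over the batches gives $R(N,n)=O(nG^{-\gamma}+\sqrt n)$. This proves
the theorem with $c=\gamma/(2A+6)$.
\end{proof}

\begin{corollary}
$S(n)=\log n!+O(n^{1-c})$. The same holds for the least average number of
comparisons over all $n!$ orders.
\end{corollary}

The first claim is the case $N=0$. The second follows because the least average
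lies between $\log n!$ and $S(n)$.

\begin{remark}
Only comparisons have been counted, and not the work of choosing them. We have
not computed $c$, and the value given by the proof is very small. We prove no
lower bound beyond $R(n)\geqslant0$, so the exact order of the redundancy
remains open.
\end{remark}

\begin{thebibliography}{99}
\bibitem{Blackwell} D.~Blackwell, An analog of the minimax theorem for vector
payoffs, Pacific J. Math. 6 (1956) 1--8.
\bibitem{FJ} L.~R.~Ford, Jr. and S.~M.~Johnson, A tournament problem, Amer.
Math. Monthly 66 (1959) 387--389.
\bibitem{IT} K.~Iwama and J.~Teruyama, Improved average complexity for
comparison-based sorting, Theoret. Comput. Sci. 807 (2020) 201--219.
\bibitem{Khodak} G.~L.~Khodak, Redundancy estimates for word-based encoding of
sequences produced by a Bernoulli source (in Russian), Problemy Peredachi
Informatsii 8 (2) (1972) 21--32. English translation by Y.~A.~Reznik, arXiv,
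2007.
\bibitem{Knuth} D.~E.~Knuth, The Art of Computer Programming, Vol.~3: Sorting
and Searching, 2nd ed., Addison-Wesley, 1998.
\bibitem{Manacher} G.~K.~Manacher, The Ford--Johnson sorting algorithm is not
optimal, J. ACM 26 (1979) 441--456.
\bibitem{RZ} R.~Robere and J.~Zuiddam, Amortized circuit complexity, formal
complexity measures, and catalytic algorithms, Proc. 62nd IEEE FOCS, 2021.
\bibitem{SPP} A.~Sch\"onhage, M.~Paterson and N.~Pippenger, Finding the median,
J. Comput. System Sci. 13 (1976) 184--199.
\bibitem{Sergeev} I.~S.~Sergeev, On the upper bound of the complexity of
sorting, Comput. Math. Math. Phys. 61 (2021) 329--346. Preliminary version: On
the asymptotic complexity of sorting, ECCC TR20-096.
\bibitem{SW} F.~Stober and A.~Wei\ss, On the average case of MergeInsertion,
Theory Comput. Syst. 64 (2020) 1197--1224.
\bibitem{Strassen} V.~Strassen, The asymptotic spectrum of tensors, J. Reine
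Angew. Math. 384 (1988) 102--152.
\end{thebibliography}

\end{document}
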